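\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fn}[1]{[\![#1]\!]}

\title[Desingularization of current-vortex sheets]
{Desingularization of compressible current-vortex sheets and well-posedness of layered flows in ideal MHD}
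\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study whether a current-vortex sheet of ideal compressible magnetohydrodynamics is a limit of smooth solutions whose lifespan does not shrink with the thickness of the transition layer. For vortex sheets of the incompressible Euler equations such results are known for analytic data. We give a positive answer, without analyticity, in two and three dimensions, for smooth sheets which satisfy the stability condition of Trakhinin and of Morando, Secchi, Trebeschi and Yuan. The approximation is global in space if the field has nested magnetic surfaces, and local in space otherwise. It follows from an estimate without loss of derivatives which is independent of the profile of the flow across the magnetic surfaces. The same estimate gives existence and uniqueness when this profile is only measurable, so that infinitely many sheets may be present. The main tool is a secondary symmetrizer whose free parameter is a pseudodifferential operator on each magnetic surface.
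\end{abstract}
\maketitle

\section{Introduction}

An inviscid, perfectly conducting gas in dimension $d=2$ or $3$ obeys the equations of ideal compressible magnetohydrodynamics (MHD):
\begin{equation}\label{MHD}
\begin{cases}
\p_t\rho+\dv(\rho u)=0,\\
\p_t(\rho u)+\dv(\rho u\otimes u-H\otimes H)+\nabla q=0,\\
\p_tH-\nabla\times(u\times H)=0,\qquad \dv H=0,\\
\p_t\mathcal E+\dv\big((\mathcal E+q)u-(u\cdot H)H\big)=0 .
\end{cases}
\end{equation}
We write $u$ for the velocity, $H$ for the magnetic field, $\mathcal E$ for the total energy, $p$ for the pressure, and $q=p+\frac12|H|^2$. The density $\rho(p,S)$ is a smooth function of $p>0$ and of the entropy $S\in\R$, with $\rho>0$ and $\rho_p>0$. With $\nu=\rho_p/\rho$, smooth solutions $U=(p,u,H,S)$ satisfy the symmetric hyperbolic system
\begin{equation}\label{sym}
\begin{cases}
\nu(\p_t+u\cdot\nabla)p+\dv u=0,\\
\rho(\p_t+u\cdot\nabla)u-H\cdot\nabla H+\nabla q=0,\\
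(\p_t+u\cdot\nabla)H-H\cdot\nabla u+H\dv u=0,\\
(\p_t+u\cdot\nabla)S=0.
\end{cases}
\end{equation}
We put $n=d-1$ and denote points by $(x,y)$, where $x$ has $n$ components. A \emph{current-vortex sheet} is a weak solution which is smooth on both sides of a surface $y=\varphi(t,x)$ and satisfies there
\[
\p_t\varphi=u^\pm\cdot N,\qquad H^\pm\cdot N=0,\qquad [q]=0,\qquad N=(-\nabla_x\varphi,1).
\]
The jump $[u]=u^+-u^-$ drives the Kelvin--Helmholtz instability, and the magnetic tension opposes it. Tension prevails if
\begin{equation}\label{sheet}
|\xi\cdot[u]|<\gamma^+|\xi\cdot H^+|+\gamma^-|\xi\cdot H^-|,
\qquad \gamma:=\big(\rho(1+\nu|H|^2)\big)^{-1/2},
\end{equation}
for every vector $\xi\neq0$ tangent to the sheet.

For $d=3$, \eqref{sheet} is equivalent to the condition found by Trakhinin \cite{T05}. Local existence of sheets was proved by Chen and Wang \cite{CW} under a stronger assumption, and by Trakhinin \cite{T09} under \eqref{sheet}. For $d=2$, condition \eqref{sheet} and the existence theorem are due to Morando, Secchi, Trebeschi and Yuan \cite{MSTY}. Zhang \cite{Z} later obtained estimates without loss of regularity, together with the incompressible and zero surface tension limits. The incompressible problem was solved by Sun, Wang and Zhang \cite{SWZ}. All these works start from a sharp interface.

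A sheet is meant to describe a thin layer in which the flow varies rapidly but smoothly. To justify the model one has to show that smooth layers of thickness $\e$ exist for a time independent of $\e$ and converge to the sheet. This is the \emph{desingularization problem}. It does not follow from the theory of \eqref{sym}, whose estimates grow at the rate $\|\nabla U\|_{L^\infty}\sim\e^{-1}$. Nor does it follow from the stability of the sheet, which says nothing about waves of length comparable to $\e$.

For the incompressible Euler equations in the plane, desingularization was achieved by Benedetto and Pulvirenti \cite{BP}, Caflisch, Lombardo and Sammartino \cite{CLS}, and Enciso, Fern\'andez and Meyer \cite{EFM2}. The last authors recently settled the three-dimensional case \cite{EFM3}, using a foliation of the layer by almost parallel surfaces. These theorems require analytic data. A related theory concerns solutions which are rough across a linearly degenerate characteristic foliation. We refer to Serre \cite{Se} and Corli and Gu\`es \cite{CG} for one space dimension. In several dimensions, Cheverry, Gu\`es and M\'etivier \cite{CGM} constructed large oscillations of the entropy in gas dynamics; shear of the velocity is outside that theory. To our knowledge, desingularization of current-vortex sheets has remained open.

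In this paper we desingularize smooth sheets under \eqref{sheet}, with no restriction on their amplitude (Theorem \ref{thm1}). The scale $\e$ turns out to play no role in the estimates. We consider data which, on the magnetic surface with label $a$, take the value $\mathbf U_0(x,a,\zeta(a))$. Here $\mathbf U_0(x,a,z)$ is a smooth family of states and $\zeta$ is an arbitrary profile. We assume that any two members of the family satisfy \eqref{sheet}, with a margin proportional to $|z-z'|$. For prepared data the lifespan is then independent of $\zeta$ (Theorem \ref{thm2}), and the problem remains well-posed for measurable $\zeta$ (Theorem \ref{thm3}).

Our starting point is the key idea of \cite{MSTY}, which goes back to \cite{T05}. System \eqref{sym} has a secondary symmetrizer with a free parameter $\lambda$, positive for $|\lambda|<\gamma$. Under \eqref{sheet} one can choose $\lambda^\pm$ so that $u-\lambda H$ does not jump, and this removes the leading boundary term from the energy identity. In a layer there are two further difficulties. First, for $d=3$ no function $\lambda$ makes $u-\lambda H$ constant across a general layer. We therefore let $\lambda$ depend on the tangential frequency $\xi$, and obtain it by dividing $\xi\cdot u$ by $\xi\cdot H$ with a slowly varying remainder. Second, the normal derivative of $q$ changes by $O(1)$ across the layer. This produces an interchange term with a coefficient of size $\e^{-1}$. The same division controls this term, in the spirit of Suydam's criterion \cite{Su} for stabilization by magnetic shear. No Nash--Moser iteration is needed.

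Section \ref{s2} rewrites the equations in coordinates adapted to the magnetic surfaces, and Section \ref{s3} states the results. We linearize in Section \ref{s4}, construct the symmetrizer in Section \ref{s5}, and prove the energy estimate in Section \ref{s6}. Section \ref{s7} gives the uniform lifespan. Thin layers are constructed in Section \ref{s8}, and the proofs are completed in Section \ref{s9}.

\section{Reformulation of the Problem in Flux Coordinates}\label{s2}

\subsection{Layered solutions}
We work on $\T^n\times\T$, where $\T=\R/2\pi\mathbb Z$. A flow has \emph{nested magnetic surfaces} if there is a function $a(t,x,y)$, with $a-y$ periodic and $\p_ya>0$, such that
\begin{equation}\label{label}
(\p_t+u\cdot\nabla)a=0,\qquad H\cdot\nabla a=0 .
\end{equation}
As an auxiliary device, we allow a source $F=(f_0,f)(t,x,a)$ on the right of the first two equations in \eqref{sym}. Together with the first equation in \eqref{label}, we still have a symmetric hyperbolic system for $(U,a-y)$. Both $\dv H$ and $H\cdot\nabla a$ solve $\p_t\phi+\dv(\phi u)=0$. Hence they vanish if they vanish initially.

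Let $y=Y(t,x,a)$ be the inverse function, and take $(t,x,a)$ as independent variables. \emph{From now on $\nabla$ and $\dv$ act on $x$ only.} We write
\[
u=(v,u_d),\quad H=(b,H_d),\quad D=\p_t+v\cdot\nabla,\quad B=b\cdot\nabla,\quad N=(-\nabla Y,1).
\]
Let $\theta$ be the full divergence of $u$ and let $g=\p_yq$. The equations become
\begin{equation}\label{flux}
\begin{cases}
\nu Dp+\theta=f_0,\\
\rho Du-BH+(\nabla q,0)+gN=f,\\
DH-Bu+\theta H=0,\qquad DS=0,
\end{cases}
\end{equation}
together with
\begin{equation}\label{kin}
\begin{gathered}
u_d=DY,\qquad H_d=BY,\qquad \p_aY=J,\qquad \p_aq=Jg,\\
J\theta=J\dv v+DJ,\qquad \dv(Jb)=0 .
\end{gathered}
\end{equation}
We call $Z=(\p_t,\nabla)$ the tangential derivatives.

\begin{Definition}
A \emph{layered solution} is a solution of \eqref{flux}--\eqref{kin} such that $U,Y-a,J,g,F$ are periodic, measurable in $a$, and bounded with their tangential derivatives of order at most $4$, and such that $p$ and $J$ have positive lower bounds.
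\end{Definition}

For a layered solution, $q,Y$ and their first tangential derivatives are Lipschitz in $a$. In the new variables, the fluxes of \eqref{MHD} in the direction $a$ are $0$, $qN$, $0$ and $q\p_tY$. The product rule applies to them, so a layered solution with $F=0$ is a weak solution of \eqref{MHD}. A \emph{smooth sheet with nested magnetic surfaces} is a layered solution which is $C^\infty$ in $(t,x,a)$ for $0\le a\le2\pi$. Its discontinuity lies at $a=0$ modulo $2\pi$.

\subsection{The system on a magnetic surface}
Fix $a$, and regard $V=(q,Y)$ and $F$ as given functions of $(t,x)$. In terms of $W=(v,b,S)$ we have
\begin{equation}\label{UW}
u=(v,DY),\qquad H=(b,BY),\qquad p=q-\tfrac12|H|^2,\qquad\theta=f_0-\nu Dp .
\end{equation}
Let $\tau$ be the $d\times n$ matrix with columns $(e_i,\p_iY)$. Since $\tau^TN=0$, \eqref{flux} gives
\begin{equation}\label{surf}
\tau^T(\rho Du-BH-f)+\nabla q=0,\qquad \tau^T(DH-Bu+\theta H)=0,\qquad DS=0 .
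\end{equation}
With $\Sigma=\tau^T\tau>0$, the terms which contain derivatives of $W$ are
\[
\rho\Sigma Dv-\Sigma Bb,\qquad (\Sigma+\nu\,\Sigma b\otimes\Sigma b)Db-\Sigma Bv,\qquad DS .
\]
Thus \eqref{surf} is a quasilinear symmetric hyperbolic system for $W$ in the variables $(t,x)$. It involves $F$ and at most two tangential derivatives of $V$. Once it is solved, $J$ and $g$ are found from
\begin{equation}\label{Jg}
DJ=J(\theta-\dv v),\qquad g=f_d-\rho Du_d+BH_d .
\end{equation}
Since $[D,B]=(Db-Bv)\cdot\nabla$, we have $DH-Bu+\theta H=\tau(Db-Bv+\theta b)$. Therefore the induction equation is equivalent to
\begin{equation}\label{h}
Dh=h\cdot\nabla v-h\dv v,\qquad h:=Jb,
\end{equation}
which propagates $\dv h=0$. If this constraint holds initially, then \eqref{flux}--\eqref{kin} is equivalent to \eqref{UW}--\eqref{Jg} and the relation $\p_aV=(Jg,J)$. Only this last relation couples different surfaces.

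\section{Function Spaces and Main Theorems}\label{s3}

\subsection{Notations}
We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and scalar product of $L^2(\T^n_x\times\T_a)$, and $|\phi|_m=\max_{|\alpha|\le m}\sup|Z^\alpha\phi|$.

Fix $\kappa\in(0,1)$ and let $I=[-1-\kappa,1+\kappa]$. A \emph{family}, written in bold type, is a function which depends also on a variable $z\in I$. Its norm is
\[
\fn{\boldsymbol\phi}_m=\max_{|\alpha|\le m,\ j\le1}\ \sup|\p_{t,x,z}^\alpha\p_a^j\boldsymbol\phi| .
\]
A \emph{profile} is a measurable map $\zeta:\T\to[-1,1]$, and $\boldsymbol\phi|_\zeta$ denotes $\boldsymbol\phi(t,x,a,\zeta(a))$. The profile will be unrestricted on a closed set $\cA\subset\T$, possibly all of $\T$. The closed $\kappa$-neighbourhood of $\cA$ is $\cA_\kappa$.

\begin{Definition}
A family of states $\mathbf U$ is \emph{$\kappa$-stable} if $\mathbf p\ge\kappa$ everywhere and
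\begin{equation}\label{stab}
(\boldsymbol\gamma|\xi\cdot\mathbf b|)(z)+(\boldsymbol\gamma|\xi\cdot\mathbf b|)(z')-|\xi\cdot(\mathbf v(z)-\mathbf v(z'))|\ge\kappa|z-z'|
\end{equation}
for all $x$, all $a\in\cA_\kappa$, all $z,z'\in I$ and all unit vectors $\xi\in\R^n$.
\end{Definition}

\begin{Definition}
Initial data $(q,Y,\p_tY,W)|_{t=0}=(q_0,Y_0,Y_1,\mathbf W_0|_\zeta)$ are \emph{$(M,\kappa)$-admissible} if
\begin{enumerate}
\item[(i)] $\zeta$ is locally Lipschitz outside $\cA$, with $|\zeta'|\le M$ there;
\item[(ii)] $J\ge\kappa$ and $\dv(Jb)=0$ at $t=0$;
\item[(iii)] the family $\mathbf U_0$ obtained from $\mathbf W_0$ by \eqref{UW} is $\kappa$-stable.
\end{enumerate}
\end{Definition}

\subsection{Compatibility conditions}\label{s32}
Let smooth families $\mathbf W_0$, $\mathbf J_0>0$ and $\mathbf F$ be given. Let $V$ be a formal power series in $t$ with coefficients in $C^\infty(\T^n)$. For fixed $(a,z)$, equations \eqref{surf}--\eqref{Jg} with data $(\mathbf W_0,\mathbf J_0)$ have a unique formal solution, provided $p>0$ at $t=0$. We set
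\[
\Phi(a,z,V)=(Jg,J).
\]
Each coefficient of this series is a smooth function of $(x,a,z)$ and of finitely many $x$-derivatives of finitely many coefficients of $V$.

\begin{Definition}
The data are \emph{compatible} if there is a formal series $V(a)$, with $q=q_0+O(t)$, $Y=Y_0+tY_1+O(t^2)$ and $(q,Y-a)$ periodic, whose coefficients and all their $x$-derivatives are Lipschitz in $a$, such that
\begin{equation}\label{ode}
\p_aV=\Phi(a,\zeta(a),V)\qquad\text{for almost every }a .
\end{equation}
\end{Definition}

For a single sheet this is the usual requirement that the formal time derivatives of $q$ and $u\cdot N$ do not jump.

\subsection{Tangential pseudodifferential operators}\label{s33}
For a scalar symbol $\sigma(t,x,a,\xi)$ put $\Op(\sigma)\phi=\sum_{\xi\in\mathbb Z^n}\sigma\,\hat\phi(\xi)e^{ix\cdot\xi}$. We denote by $\Psi^j$ the operators for which $\sigma$ and $\p_t\sigma$ are bounded in $S^j_{1,0}$, uniformly in $(t,a)$. Only measurability in $a$ is required. Homogeneous symbols are cut off in $|\xi|<1$. All our operators preserve real functions.

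We use the following standard facts \cite[Chapter 0]{Ta}. Operators of $\Psi^j$ map $H^{r+j}_x$ to $H^r_x$. We have $\Psi^i\Psi^j\subset\Psi^{i+j}$ and $[\Psi^i,\Psi^j]\subset\Psi^{i+j-1}$. Up to terms two orders lower, the symbols of $\Op(\sigma)^*$ and $\Op(\sigma)\Op(\sigma')$ are $\bar\sigma-i\p_\xi\cdot\p_x\bar\sigma$ and $\sigma\sigma'-i\p_\xi\sigma\cdot\p_x\sigma'$. In particular,
\begin{equation}\label{skew}
|\la A\phi,\phi\ra|\le C\|\phi\|^2\quad\text{if $A\in\Psi^1$ has imaginary principal symbol.}
\end{equation}
If the principal symbol of $A\in\Psi^0$ has modulus at most $\vartheta<\vartheta'$, G\aa rding's inequality gives
\begin{equation}\label{gard}
\|A\phi\|\le\vartheta'\|\phi\|+C\|(1-\Delta_x)^{-1/2}\phi\| .
\end{equation}
Each of these bounds requires only finitely many derivatives of the symbols, and we use them finitely many times. We fix an absolute integer $m_0\ge4$ such that $m_0$ derivatives of the basic state suffice for all these uses.

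\subsection{Main Theorems}

\begin{theorem}[Desingularization]\label{thm1}
Let $d=2$ or $3$.

{\rm(a)} Let $U$ be a smooth sheet with nested magnetic surfaces and $F=0$, satisfying \eqref{sheet} at every point of the initial discontinuity. There are $T,C>0$ and, for all small $\e>0$, solutions $U^\e\in C^\infty([0,T]\times\T^d)$ of \eqref{MHD} such that, in the physical variables,
\begin{equation}\label{L1}
|U^\e|\le C,\qquad\sup_{0\le t\le T}\|U^\e(t)-U(t)\|_{L^1(\T^d)}\le C\e^{1/2}.
\end{equation}
When each solution is written in its own flux coordinates, with $|a|\le\pi$,
\begin{equation}\label{L2}
\begin{gathered}
|ZU^\e|\le C,\qquad|\p_aU^\e|\le C\big(1+\e^{-1}\mathbf 1_{|a|\le\e}\big),\\
\sup_{0\le t\le T}\sum_{|\alpha|\le1}\|Z^\alpha(U^\e-U,Y^\e-Y)\|\le C\e^{1/2}.
\end{gathered}
\end{equation}

{\rm(b)} Let $U$ be any piecewise $C^\infty$ current-vortex sheet, defined for $t\ge0$ near a point of the initial discontinuity at which \eqref{sheet} holds. If $d=2$, assume $H^\pm\ne0$ at this point. Then there are $T>0$, a ball $\mathcal B$ centred at the point, and $C^\infty$ solutions $U^\e$ of \eqref{MHD} on $[0,T]\times\mathcal B$ which satisfy \eqref{L1} with $\mathcal B$ in place of $\T^d$.
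\end{theorem}

\begin{theorem}[Uniform lifespan]\label{thm2}
Let $s\ge s_0:=\max\{32,2m_0\}$ be an integer and $m=\lfloor s/2\rfloor+2$. Given $M$ and $\kappa$, there are $T,C>0$ with the following property. Consider $C^\infty$ data which are $(M,\kappa)$-admissible, with $\zeta$ and $\mathbf W_0$ smooth, and a source $F=\mathbf F|_\zeta$ with $\mathbf F$ smooth for $0\le t\le1$. Assume that
\begin{equation}\label{prep}
\fn{\mathbf W_0}_s+\fn{\mathbf F}_s\le M,\qquad
\big|Z^\alpha(U,Y-a,J)|_{t=0}\big|\le M\quad(|\alpha|\le s),
\end{equation}
the time derivatives being computed from the equations. Then the smooth solution exists on $[0,T]$, and
\[
\sup_{0\le t\le T}\sum_{|\alpha|\le s}\|Z^\alpha U\|+|(U,Y-a,J)|_m\le C,\qquad|\p_aU|\le C(1+|\zeta'(a)|).
\]
\end{theorem}

Note that no derivative of $\zeta$ on $\cA$ enters $T$ or $C$.

\begin{theorem}[Measurable profiles]\label{thm3}
Let $F=0$, and let $\mathbf W_0$ and $\mathbf J_0>0$ be smooth families with $\dv(\mathbf J_0\mathbf b_0)=0$. For admissible and compatible data with a measurable profile $\zeta$, there is $T>0$ such that \eqref{flux}--\eqref{kin} has a layered solution on $[0,T]$. It is unique among layered solutions with the same initial values of $(U,Y)$.
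\end{theorem}

\begin{remark}
Suppose that on $\cA_\kappa$ the data are a planar shear: $q_0$ is constant, $Y_0=a$, $Y_1=0$, $\mathbf J_0=1$ and $\mathbf W_0=\mathbf W_0(z)$. For $d=3$, one may take $\mathbf b_0=(1,z)$ and $\mathbf v_0=\lambda(z)\mathbf b_0$ with $|\lambda|<\boldsymbol\gamma$ and $\kappa$ small. If the data are smooth outside $\cA$, they are compatible for every measurable $\zeta|_\cA$. Thus Theorem \ref{thm3} covers large waves hitting a shear flow with a dense set of discontinuities. Likewise, Theorem \ref{thm2} applies uniformly in $\e$ to the oscillating profiles $\chi(a)\sin(a/\e)$, where $\chi$ is a cut-off supported in $\cA$.
\end{remark}

\begin{remark}
Condition \eqref{stab} restricts the inner structure of a layer. Theorem \ref{thm1} asserts that suitable smoothings of the sheet converge, and makes no claim about arbitrary ones. Without nested surfaces we prove only the local statement (b).
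\end{remark}

\section{Linearized Problem}\label{s4}

\subsection{The basic state}
Let $m\ge m_0$ and $T\le1$. A \emph{basic state} with constants $(K,\kappa)$ is a layered solution on $[0,T]$ such that $(U,g)=(\mathbf U,\mathbf g)|_\zeta$, the family $\mathbf U$ is $\kappa$-stable at all times, and
\begin{equation}\label{basic}
\fn{(\mathbf U,\mathbf g)}_m+|(Y-a,J,F)|_m\le K,\qquad J\ge\kappa,\qquad|\zeta'|\le K\ \text{ outside }\cA .
\end{equation}
We treat derivatives and differences of solutions at the same time.

\smallskip\noindent
\textbf{Case A.} The basic state is smooth, $k\ge1$ and $\lfloor k/2\rfloor+2\le m$. For any quantity $\phi$ we put $\phi^\alpha=Z^\alpha\phi$, except that $Y^\alpha=Z^\alpha(Y-a)$.

\smallskip\noindent
\textbf{Case B.} Here $k=1$, and a second layered solution is given, with $\tilde p\ge\kappa$ and $|(\tilde U,\tilde Y-a,\tilde J,\tilde g,\tilde F)|_4\le K$. We put $\phi^\alpha=Z^\alpha(\tilde\phi-\phi)$.

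\smallskip
In both cases we define
\begin{gather*}
E(t)=\sum_{|\alpha|\le k}\|(U^\alpha,Y^\alpha)(t)\|^2+\sum_{|\alpha|<k}\|J^\alpha(t)\|^2+\sup_{[0,T]}\sum_{|\alpha|\le k}\|F^\alpha\|^2,\\
\cM(t)=E(0)+\int_0^tE(t')\,dt' .
\end{gather*}
In Sections \ref{s4}--\ref{s6}, constants depend only on $K,\kappa,m$ and the equation of state.

\subsection{Classes of remainders}
We write $\phi\in\cL$ if $\|\phi(t)\|^2\le CE(t)$, and we set
\[
\cX=\{\phi:\ \phi,D\phi,B\phi\in\cL\},\qquad \cX^*=D\cL+B\cL+\cL,\qquad\cY=\dv\cX+\cL .
\]
Here $\dv\cX$ consists of the divergences of vector fields with components in $\cX$. Integrating $D(\phi^2)$, we get
\begin{equation}\label{low}
\|\phi(t)\|^2\le C\cM(t)\qquad\text{for }\phi\in\cX .
\end{equation}
The letter $c$ denotes any \emph{coefficient}, that is, any function with $|c|_1\le C$. Multiplication by a coefficient preserves all four classes. Operators of $\Psi^0$ preserve $\cL$, $\cX$ and $\cY$, because their commutators with $D,B,\nabla$ are bounded on $L^2$. Every operator of $\Psi^1$ has the form $\sum\p_iA_i+A_0$ with $A_i\in\Psi^0$, so $\Psi^1\cX\subset\cY$.

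Let each of $\phi,\chi$ be a smooth function of $U$, one of $J,g,\theta$, or a first tangential derivative of $U$, $Y$ or $J$. For $0<|\alpha|\le k$ and smooth $\mathcal F$ we have
\begin{equation}\label{leib}
\begin{split}
(\phi\chi)^\alpha&=\phi\chi^\alpha+\chi\phi^\alpha+\sum_{|\alpha'|<|\alpha|}(c\,\phi^{\alpha'}+c\,\chi^{\alpha'}),\\
\mathcal F(U)^\alpha&=\mathcal F'(U)U^\alpha+\sum_{|\alpha'|<|\alpha|}c\,U^{\alpha'} .
\end{split}
\end{equation}
In Case A this holds because, in each term of the Leibniz and chain rules, all factors but one carry at most $\lfloor k/2\rfloor$ derivatives. In Case B the additional terms contain an undifferentiated difference, and their other factors are coefficients. For $\alpha=0$, \eqref{leib} holds with $\chi$ and $\mathcal F'(U)$ replaced by coefficients in front of $\phi^\alpha$ and $U^\alpha$.

\begin{lemma}\label{classes}
If $|\alpha|<k$, then $U^\alpha,J^\alpha\in\cX$ and $g^\alpha,\theta^\alpha\in\cL$. If $|\alpha|\le k$, then $Y^\alpha\in\cX$ and $J^\alpha\in\cY$.
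\end{lemma}

\begin{proof}
The claim for $U^\alpha$ is clear. For $g^\alpha$ and $\theta^\alpha$, apply \eqref{leib} to their expressions in \eqref{Jg} and \eqref{UW}. Next apply \eqref{leib} to
\[
DY=u_d,\qquad BY=H_d,\qquad DJ=J\theta-J\dv v,\qquad BJ=-J\dv b .
\]
This gives $Y^\alpha\in\cX$ for $|\alpha|\le k$, and $J^\alpha\in\cX$ for $|\alpha|<k$. If $|\alpha|=k$, then $J^\alpha$ equals $\p_iJ^{\alpha'}$ or $(D-v\cdot\nabla)J^{\alpha'}$ with $|\alpha'|=k-1$. Both belong to $\cY$.
\end{proof}

\subsection{The linearized equations}
Fix $\beta$ with $|\beta|=k$ and write $\dot\phi=\phi^\beta$. We set
\[
\psi=\dot Y,\qquad \psi_a=\p_a\psi=\dot J,\qquad Q=\dot q-g\psi,\qquad G=\dot H-\nu H\dot p .
\]
Thus $\psi\in\cX$, $\psi_a\in\cY$ and $Q,G\in\cL$. The function $Q$ is Alinhac's good unknown \cite{Al} for the total pressure. We do not introduce good unknowns for $u$ and $H$, since they would contain $\p_aU$, on which we have no bound.

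\begin{lemma}\label{lin}
We have $D\dot S\in\cL$ and
\begin{gather}
\nu D\dot p+\dot\theta\in\cL,\qquad D\dot H-B\dot u+H\dot\theta\in\cL,\label{l1}\\
\rho D\dot u-B\dot H+(\nabla Q,0)+N\dot g\in\cL,\label{l2}\\
J\dot\theta-J\dv\dot v-D\psi_a\in\cY,\qquad J\dv\dot b+B\psi_a\in\cY,\label{l3}\\
N\cdot\dot u-D\psi\in\cX,\qquad N\cdot\dot H-B\psi\in\cX,\label{l4}\\
Q-\dot p-H\cdot\dot H\in\cX,\qquad J\dot g-\p_a\dot q+g\psi_a\in\cL .\label{l5}
\end{gather}
Moreover,
\begin{equation}\label{l6}
\dot\theta,\ \dot g,\ \nabla Q\in\cX^*,\qquad DG-B\dot u\in\cL,\qquad\Psi^{-1}G\subset\cX .
\end{equation}
\end{lemma}

\begin{proof}
We use \eqref{leib} and Lemma \ref{classes} throughout. Equations \eqref{flux} give $D\dot S\in\cL$, \eqref{l1} and \eqref{l2}. For \eqref{l2}, note that $\dot N=(-\nabla\psi,0)$ and $\nabla\dot q-g\nabla\psi=\nabla Q+\psi\nabla g$.

The last two relations in \eqref{kin} give \eqref{l3}. The only remainders not in $\cL$ have the form $cJ^\alpha$ with $|\alpha|=k$, and they lie in $\cY$. The first two relations in \eqref{kin} give \eqref{l4}, with remainders $cU^\alpha$ and $c\nabla Y^\alpha$, $|\alpha|<k$, which lie in $\cX$. The identities $q=p+\frac12|H|^2$ and $\p_aq=Jg$ give \eqref{l5}.

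By \eqref{l1}, $\dot\theta\in\cX^*$ and $DG-B\dot u\in\cL$. The last component of \eqref{l2} gives $\dot g\in\cX^*$, and then the other components give $\nabla Q\in\cX^*$. Finally let $A\in\Psi^{-1}$. Then $BAG\in\cL$, and $DAG=AB\dot u$ modulo $\cL$, so $DAG\in\cL$.
\end{proof}

\section{Stability Condition and the Secondary Symmetrizer}\label{s5}

We first examine \eqref{stab} as a condition on the two functions $\ell=\boldsymbol\gamma\,\xi\cdot\mathbf b$ and $w=\xi\cdot\mathbf v$ of $z$.

\begin{lemma}\label{onedim}
Let $\ell,w$ have $C^2(I)$ norms at most $K$, and suppose that
\begin{equation}\label{lw}
|\ell(z)|+|\ell(z')|-|w(z)-w(z')|\ge\kappa|z-z'|\qquad(z,z'\in I).
\end{equation}
Put $\vartheta_0=K/(K+\kappa)$. There is $\eta=\eta(K,\kappa)>0$ such that:
\begin{enumerate}
\item[(a)] $|w(z)-w(z')|\le\vartheta_0(|\ell(z)|+|\ell(z')|)$ on $I\times I$.
\item[(b)] If $\min_{[-1,1]}|\ell|\le\eta$, then $\ell$ has a zero $z_*$ with $|z_*|\le1+\kappa/2$, and $|\ell(z)|\ge\kappa|z-z_*|$ on $I$.
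\item[(c)] Any pair $(\tilde\ell,\tilde w)$ which is $\eta$-close to $(\ell,w)$ in $C^1(I)$ satisfies \eqref{lw} with $\kappa/2$ on the right.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from $|w(z)-w(z')|\le K|z-z'|$. Taking $|z-z'|=r\le1$ in \eqref{lw}, Taylor's formula gives $\kappa r\le2|\ell|+(|\ell'|-|w'|)r+Kr^2$ at $z$. We choose $r=|\ell|^{1/2}$, or let $r\to0$ if $\ell=0$, and obtain
\begin{equation}\label{root}
|\ell'|-|w'|\ge\kappa-(K+2)|\ell|^{1/2}\qquad\text{wherever }|\ell|\le1 .
\end{equation}
For small $\eta$, this gives $|\ell'|\ge\kappa/2$ wherever $|\ell|\le\eta$. Starting from such a point of $[-1,1]$ and moving so that $|\ell|$ decreases, we reach a zero within distance $2\eta/\kappa\le\kappa/2$. Then \eqref{lw} with $z'=z_*$ completes (b).

For (c), fix a small $r$ and let $\eta\le\kappa r/8$. If $|z-z'|\ge r$, the left side of \eqref{lw} changes by at most $4\eta\le\frac\kappa2|z-z'|$. Let $|z-z'|<r$. If $|\tilde\ell(z)|\ge(K+2)r$, the claim follows from $|\tilde w'|\le K+1$. Otherwise $|\ell(z)|\le(K+3)r$. By \eqref{root}, the left side for $(\tilde\ell,\tilde w)$ is then at least
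\[
|\tilde\ell(z)-\tilde\ell(z')|-|\tilde w(z)-\tilde w(z')|\ge(\kappa-Cr^{1/2})|z-z'| ,
\]
which suffices for small $r$.
\end{proof}

The next lemma replaces the choice $[u-\lambda H]=0$ of \cite[Lemma 5.1]{MSTY} and \cite{T05}. Its point is that $\omega$ and $\sigma_*$ are Lipschitz in $a$, whatever the profile.

\begin{lemma}\label{division}
Consider a basic state, and let $\xi$ range over the unit sphere.
\begin{enumerate}
\item[(a)] There are $\vartheta=\vartheta(K,\kappa)<1$ and real functions $\omega,\lambda$ of $(t,x,a,\xi)$, respectively odd and even in $\xi$, such that
\begin{equation}\label{lambda}
\xi\cdot v=\omega+\lambda\,\xi\cdot b,\qquad|\lambda|\le\vartheta\gamma .
\end{equation}
The derivatives in $(t,x,\xi)$ of $\omega$, $\p_a\omega$ and $\lambda$ of order at most $m-2$ are bounded by $C$.
\item[(b)] Let $\boldsymbol\sigma$ be a real family, depending also on $\xi$ and even in $\xi$. Assume $\fn{\boldsymbol\sigma}_r\le C$ for some $2\le r\le m$, derivatives in $\xi$ included. Then
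\[
\boldsymbol\sigma|_\zeta=\sigma_*+\mu\,\xi\cdot b ,
\]
with $\sigma_*$ even and $\mu$ odd in $\xi$. The derivatives in $(t,x,\xi)$ of $\sigma_*$, $\p_a\sigma_*$ and $\mu$ of order at most $r-2$ are bounded by $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The required relations are preserved by convex combinations, and by taking the appropriate even and odd parts in $\xi$. By a partition of unity it suffices to work on a ball in the variables $(t,x,a,\xi)$, of a small radius depending only on $K,\kappa$.

If the ball contains no point with $a\in\cA$, then $|\zeta'|\le K$ on it. We take $\lambda=\mu=0$, $\omega=\xi\cdot v$ and $\sigma_*=\boldsymbol\sigma|_\zeta$. Otherwise $a\in\cA_\kappa$ on the ball, and Lemma \ref{onedim} applies to $\ell=\boldsymbol\gamma\,\xi\cdot\mathbf b$ and $w=\xi\cdot\mathbf v$, with a larger $K$. We choose $\omega,\sigma_*$ below and put
\begin{equation}\label{quot}
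\lambda=\Big(\boldsymbol\gamma\,\frac{w-\omega}{\ell}\Big)\Big|_\zeta,\qquad
\mu=\Big(\boldsymbol\gamma\,\frac{\boldsymbol\sigma-\sigma_*}{\ell}\Big)\Big|_\zeta .
\end{equation}

Suppose first that $\min_{[-1,1]}|\ell|\ge\eta/2$ at the centre of the ball. There, by Lemma \ref{onedim}(a), the closed intervals with midpoint $w(z)$ and radius $\vartheta_0|\ell(z)|$ meet pairwise. Hence they have a common point, which we take as the constant $\omega$. For $|z|\le1$ we then have $|\ell|\ge\eta/4$ and $|w-\omega|\le\frac12(1+\vartheta_0)|\ell|$ on the whole ball. We take $\sigma_*=0$.

In the remaining case, Lemma \ref{onedim}(b) gives at each point of the ball a unique zero $z_*(t,x,a,\xi)$ of $\ell$, with $|\ell'(z_*)|\ge\kappa$. The implicit function theorem bounds its derivatives, including one derivative in $a$. We take $\omega=w(z_*)$ and $\sigma_*=\boldsymbol\sigma(z_*)$. The quotients in \eqref{quot} are ratios of divided differences at $z_*$, and the denominator $\ell(z)/(z-z_*)$ has modulus at least $\kappa$. So they have the stated regularity. Lemma \ref{onedim}(a) with $z'=z_*$ gives $|\lambda|\le\vartheta_0\gamma$.
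\end{proof}

We extend $\lambda$ and $\omega$ homogeneously, with degrees $0$ and $1$, and set $\Lambda=\Op(\lambda)$ and $\Omega=\Op(i\omega)$. By \eqref{lambda},
\begin{equation}\label{X}
D-\Lambda B=X\ \text{ modulo }\Psi^0,\qquad X:=\p_t+\Omega,\qquad\Omega_a:=[\p_a,X]\in\Psi^1 .
\end{equation}
The secondary symmetrizer is the quadratic form
\[
\mathcal H=\frac12\int J\big(\nu\dot p^2+\rho|\dot u|^2+|\dot H|^2+\dot S^2\big)\,dx\,da-\la J\rho\dot u,\Lambda G\ra=:\mathcal H_0-\mathcal H_1 .
\]
When $\Lambda$ is a function, this is the form used in \cite{T05,MSTY}.

\begin{lemma}\label{pos}
We have $|\mathcal H|\le CE$ and $\|\dot U\|^2\le C\mathcal H+C\cM$.
\end{lemma}

\begin{proof}
The first bound is clear. By the Cauchy--Schwarz inequality and the definition of $\gamma$,
\[
\rho\gamma^2|G|^2\le\rho\gamma^2(1+\nu|H|^2)(|\dot H|^2+\nu\dot p^2)=|\dot H|^2+\nu\dot p^2 .
\]
Fix $\vartheta'\in(\vartheta,1)$. We apply \eqref{gard} to $(J\rho)^{1/2}\Lambda(J\rho)^{-1/2}\gamma^{-1}$, whose principal symbol is $\lambda/\gamma$, and get
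\[
|\mathcal H_1|\le\vartheta'\mathcal H_0+C\|\dot u\|\,\|(1-\Delta_x)^{-1/2}G\| .
\]
The last norm is at most $C\cM^{1/2}$ by \eqref{l6} and \eqref{low}. Young's inequality concludes the proof.
\end{proof}

\section{Energy Estimates for the Linearized Problem}\label{s6}

\begin{theorem}\label{energy}
In Cases A and B, $E(t)\le CE(0)$ for $0\le t\le T$.
\end{theorem}

For functions of time we write $\mathcal N\approx0$ if, for every $\delta>0$,
\[
\Big|\int_0^t\mathcal N\,dt'\Big|\le\delta E(t)+C_\delta\cM(t).
\]
Clearly $\la\cL,\cL\ra\approx0$. Integration by parts in $(t,x)$ and \eqref{low} give the first of the following rules. The second follows from it, because $\nabla Q\in\cX^*$:
\begin{equation}\label{rules}
\la\cX^*,\cX\ra\approx0,\qquad\la Q,\cY\ra\approx0 .
\end{equation}

\subsection{The energy identity}

\begin{lemma}\label{identity}
We have
\[
\frac{d\mathcal H}{dt}+\la\dot q-g\psi,X\psi_a\ra+\la\p_a\dot q-g\psi_a,X\psi\ra\approx0 .
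\]
\end{lemma}

\begin{proof}
Multiply the equations for $\dot p,\dot u,\dot H,\dot S$ in Lemma \ref{lin} by $J\dot p$, $J\dot u$, $J\dot H$, $J\dot S$ and integrate. We get
\[
\frac{d\mathcal H_0}{dt}+\la J\dot\theta,\dot p+H\cdot\dot H\ra+\la J\dot v,\nabla Q\ra+\la J\dot g,N\cdot\dot u\ra\approx0 .
\]
By \eqref{l4}--\eqref{l6} and \eqref{rules}, we may replace $\dot p+H\cdot\dot H$ by $Q$, and $N\cdot\dot u$ by $D\psi$. By \eqref{l3} we may then replace $J\dot\theta$ by $J\dv\dot v+D\psi_a$. Since $\la J\dv\dot v,Q\ra+\la J\dot v,\nabla Q\ra\approx0$, we obtain
\begin{equation}\label{H0}
\frac{d\mathcal H_0}{dt}+\la Q,D\psi_a\ra+\la J\dot g,D\psi\ra\approx0 .
\end{equation}

Next, $[D,\Lambda]$ is bounded on $L^2$, so \eqref{l2} and \eqref{l6} give
\[
\frac{d\mathcal H_1}{dt}\approx\la J\rho\dot u,\Lambda B\dot u\ra+\la J(B\dot H-(\nabla Q,0)),\Lambda G\ra-\la J\dot g,N\cdot\Lambda G\ra .
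\]
The first term is $\approx0$ by \eqref{skew}. In the second we insert $G=\dot H-\nu H\dot p$. By \eqref{skew}, $\la JB\dot H,\Lambda\dot H\ra\approx0$. By \eqref{l3} and \eqref{rules},
\[
-\la J\nabla Q,\Lambda\dot b\ra\approx\la Q,\Lambda(J\dv\dot b)\ra\approx-\la Q,\Lambda B\psi_a\ra .
\]
The functions $B\dot H$ and $\nabla Q$ are bounded by $CE^{1/2}$ in $L^2_aH_x^{-1}$, and $[\Lambda,H]\in\Psi^{-1}$. Hence, using \eqref{l5} and \eqref{skew},
\begin{align*}
-\la J(B\dot H-(\nabla Q,0)),\Lambda(\nu H\dot p)\ra&\approx\la J(BQ-H\cdot B\dot H),\Lambda(\nu\dot p)\ra\\
&\approx\la JB\dot p,\Lambda(\nu\dot p)\ra\approx0 .
\end{align*}
For the third term, $N\cdot H=0$ gives
\[
N\cdot\Lambda G=\Lambda(N\cdot\dot H)+\sum_i[N_i,\Lambda]G_i .
\]
By \eqref{l4} and \eqref{l6}, this equals $\Lambda B\psi$ modulo $\cX$. Altogether,
\begin{equation}\label{H1}
\frac{d\mathcal H_1}{dt}+\la Q,\Lambda B\psi_a\ra+\la J\dot g,\Lambda B\psi\ra\approx0 .
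\end{equation}

Subtract \eqref{H1} from \eqref{H0} and use \eqref{X}. The remainder in $\Psi^0$ maps $\psi_a$ into $\cY$ and $\psi$ into $\cX$, so \eqref{rules} removes it. Finally $X\psi\in\cL$, and \eqref{l5} allows us to replace $J\dot g$ by $\p_a\dot q-g\psi_a$.
\end{proof}

\subsection{Estimate of the interchange term}
For a smooth layer, $\la g\psi,\psi_a\ra=-\frac12\int\p_ag\,\psi^2$, and $\p_ag$ has the size of $\zeta'$. Nevertheless this term is of lower order.

\begin{lemma}\label{inter}
Let $A=\Op(\boldsymbol\sigma|_\zeta)$ modulo $\Psi^{-1}$, where $\boldsymbol\sigma$ is homogeneous of degree $0$ and is as in Lemma \ref{division}{\rm(b)} with $r=m-4$. Then
\[
|\la A\psi,\psi_a\ra|\le C(\cM E)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $A_*$ be the symmetric part of $\Op(\sigma_*)$. Then $[\p_a,A_*]$ is bounded on $L^2$, so
\[
|\la A_*\psi,\psi_a\ra|=\tfrac12|\la[\p_a,A_*]\psi,\psi\ra|\le C\|\psi\|^2 .
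\]
By Lemma \ref{division}(b), $A-A_*=A_1B+A_2$ with $A_1,A_2\in\Psi^{-1}$. Write $\psi_a=\dv\phi_1+\phi_2$ with $\phi_1\in\cX$ and $\phi_2\in\cL$. Integrating by parts in $x$,
\[
|\la(A-A_*)\psi,\psi_a\ra|\le C(\|B\psi\|+\|\psi\|)\|\phi_1\|+C\|\psi\|\,\|\phi_2\| .
\]
It remains to apply \eqref{low} to $\psi$ and $\phi_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{energy}]
We rewrite the terms in Lemma \ref{identity}. Integration by parts in $a$ gives
\[
\la\dot q,X\psi_a\ra+\la\p_a\dot q,X\psi\ra=-\la Q,\Omega_a\psi\ra-\la g\psi,\Omega_a\psi\ra\approx0 .
\]
Here we used $\Omega_a\psi\in\cY$, \eqref{rules} and \eqref{skew}. This cancellation is the purpose of \eqref{lambda}. The other two terms are
\[
-\la g\psi,X\psi_a\ra-\la g\psi_a,X\psi\ra=-\frac d{dt}\la g\psi,\psi_a\ra+\la A\psi,\psi_a\ra,
\]
where $A=(\p_tg)-g\Omega-\Omega^*g$. The first order symbols cancel. By the formulas of Section \ref{s33}, $A=\Op(\boldsymbol\sigma|_\zeta)$ modulo $\Psi^{-1}$, with
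\[
\boldsymbol\sigma=\p_t\mathbf g+\dv(\mathbf g\,\p_\xi\omega).
\]
This symbol is real, even, and homogeneous of degree $0$. Hence Lemma \ref{inter} applies both to $A$ and to multiplication by $g$, and we conclude that $d\mathcal H/dt\approx0$.

By Lemma \ref{pos}, $\|\dot U(t)\|^2\le\delta E(t)+C_\delta\cM(t)$ for every $\delta>0$. We sum over $|\beta|=k$. All other terms of $E$ are at most $C\cM$, by Lemma \ref{classes} and \eqref{low}. For small $\delta$ we obtain $E\le C\cM$, and Gr\"onwall's lemma ends the proof.
\end{proof}

\begin{remark}
The only functions differentiated in $a$ were $\dot q$, $\psi$, $X\psi$, $\omega$ and $\sigma_*$. Thus in Case B both solutions may be discontinuous.
\end{remark}

\section{Uniform Estimates for the Nonlinear Problem}\label{s7}

We use the classical theory of quasilinear symmetric hyperbolic systems \cite{Ka}, \cite[Chapter 2]{Ma}. Smooth periodic data have a unique smooth local solution. It continues as long as it stays in a compact set of hyperbolic states and its first derivatives stay bounded. In at most two space dimensions and for $r\ge3$, a lifespan and an $H^r$ bound are determined by the $H^r$ norm of the data, their distance to the boundary of the state space, and the $C^r$ norms of the coefficients.

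\begin{proof}[Proof of Theorem \ref{thm2}]
Take the local smooth solution, and let $V=(q,Y)$. For each $(a,z)$, let $\mathbf W$ solve \eqref{surf} with this $V(\cdot,\cdot,a)$, with source $\mathbf F$ and with data $\mathbf W_0$. Define $\mathbf U$ and $\mathbf g$ by \eqref{UW} and \eqref{Jg}. Uniqueness for \eqref{surf} gives $(U,g)=(\mathbf U,\mathbf g)|_\zeta$.

At $t=0$, the derivatives which occur in \eqref{basic} can be computed from \eqref{surf}. They involve $\mathbf W_0$, $\mathbf F$, and tangential derivatives of $V$ and $\p_aV=(Jg,J)$ of order at most $m+2$. By \eqref{prep}, the norm in \eqref{basic}, taken at $t=0$, is at most some $K_0=K_0(M,\kappa,s)\ge M$. Put $K=K_0+1$.

Suppose that the solution is a basic state with constants $(K,\kappa/2)$ on $[0,T']$. This is true for small $T'$, by Lemma \ref{onedim}(c). Theorem \ref{energy} in Case A, with $k=s$, gives $E\le R$ on $[0,T']$, where $R=R(M,\kappa,s)$. We now derive pointwise bounds. Their constants $C_R$ depend only on $M,\kappa,s$.

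By Lemma \ref{classes} and \eqref{leib}, $\|Z^\alpha\p_aV\|\le C_R$ for $|\alpha|\le s-1$. The embeddings $H^1(\T)\subset L^\infty$ and $H^2(\T^n)\subset L^\infty$ yield
\[
|(q,Y-a)|_{s-3}\le C_R .
\]
So the coefficients of \eqref{surf} are bounded in $C^{s-5}$, uniformly in $a$. If $T'\le T_1(M,\kappa,s)$, then $\mathbf W$ is bounded in $H^{s-5}_x$. Differentiating \eqref{surf} in $z$ gives linear symmetric hyperbolic systems, and time derivatives are read off from the equations. Hence $\p_t^i\p_z^j\mathbf W$ is bounded in $H_x^{s-5-i-j}$, and $\mathbf W$ is bounded in $C^{s-7}_{t,x,z}$. Now \eqref{Jg} gives
\[
|(J,g)|_{s-8}\le C_R,\qquad\text{and so}\qquad|\p_aV|_{s-8}\le C_R .
\]
Next we differentiate \eqref{surf} in $a$ at fixed $z$, so that $\zeta'$ does not appear. The function $\p_a\mathbf W$ solves a linear symmetric hyperbolic system whose coefficients, source and data are bounded in $C^{s-10}$. It is therefore bounded in $C^{s-12}_{t,x,z}$. Since $s-13\ge m+1$, we conclude that
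\[
\fn{(\mathbf U,\mathbf g)}_{m+1}+|(Y-a,J,F)|_{m+1}\le C_R .
\]

Integrating in time, the norm in \eqref{basic} is at most $K_0+C_RT'$, and $\mathbf p,J\ge\kappa-C_RT'$. The functions $\ell,w$ differ from their initial values by at most $C_RT'$ in $C^1(I)$. Choose $T\le\min\{T_1,1\}$ so that $C_RT\le\min\{\frac12,\frac\kappa4,\frac\eta2\}$, where $\eta$ is given by Lemma \ref{onedim}(c) for the initial data. For $T'\le T$, all assumptions on the basic state then hold with room to spare.

Finally, $\p_aU=(\p_a\mathbf U+\zeta'\p_z\mathbf U)|_\zeta$, and $J$ is bounded above and below. For the given smooth $\zeta$, the first derivatives of $(U,a)$ in the physical variables are therefore bounded, and the solution continues beyond $T'$. So does $\mathbf W$. By continuity, the solution exists on $[0,T]$ and is a basic state there. The stated bounds follow.
\end{proof}

\section{Construction of Approximate Solutions}\label{s8}

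In this section $(U,Y)$ is a smooth sheet with nested magnetic surfaces which satisfies \eqref{sheet} at $t=0$. We allow a source $F$ which is smooth on each side. After a cut-off in time, $F$ is defined for $0\le t\le1$. We fix $s=s_0$ and take $a\in[-\pi,\pi]$.

\subsection{The inner structure of the layer}
If $\phi$ is smooth on each side of $a=0$, let $\phi^\pm$ be the smooth extensions of its restrictions to $\pm a>0$ given by Seeley's operator \cite{See}. This operator is linear, acts on $a$ only, and can be chosen to use only values with $|a|$ as small as we wish. For small $|a|$ put
\[
\phi^\sharp=\tfrac{1+z}2\,\phi^++\tfrac{1-z}2\,\phi^- .
\]

\begin{lemma}\label{inner}
For small $\kappa$ and small $|a|$ there are smooth families $\mathbf W_0$ and $\mathbf J_0>0$, with $\dv(\mathbf J_0\mathbf b_0)=0$, which equal the initial values of $(W,J)$ for $z=\sgn a$. At $a=0$ they satisfy $\mathbf p_0\ge2\kappa$, and \eqref{stab} with $2\kappa$ on the right.
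\end{lemma}

\begin{proof}
The vectors $[u],H^\pm$ are tangent to the sheet. So \eqref{sheet} means that $|\xi\cdot[v]|<\gamma^+|\xi\cdot b^+|+\gamma^-|\xi\cdot b^-|$ for all $\xi\in\R^n\setminus\{0\}$. In particular $b^+,b^-$ span $\R^n$. At $t=a=0$ there are smooth functions $\lambda^\pm(x)$ with
\[
v^+-\lambda^+b^+=v^--\lambda^-b^-=:v_*,\qquad|\lambda^\pm|<\gamma^\pm .
\]
For $n=2$, expand $[v]$ in the basis $b^+,b^-$ and take $\xi\perp b^\mp$. For $n=1$ use the formula of \cite[Lemma 5.1]{MSTY},
\[
\lambda^\pm=\pm\sgn(b^\pm)\,\frac{\gamma^\pm[v]}{\gamma^+|b^+|+\gamma^-|b^-|},
\]
which is smooth because $J^\pm b^\pm$ does not depend on $x$.

At $t=0$ put $\mathbf J_0=J^\sharp$, $\mathbf J_0\mathbf b_0=(Jb)^\sharp$ and $\mathbf S_0=S^\sharp$. For $a=0$ and $|z|\le1$, $\mathbf H_0$ is a convex combination of $H^\pm$, so $\mathbf p_0\ge\min p^\pm>0$. At $a=0$ define
\[
\mathbf v_0=v_*+(\lambda/\gamma)^\sharp\,\boldsymbol\gamma_0\mathbf b_0 .
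\]
This equals $v^\pm$ for $z=\pm1$. Extend it to $a\ne0$ so that $\mathbf v_0-v^\sharp$ does not depend on $a$.

On an interval slightly larger than $[-1,1]$ we still have $\mathbf J_0,\mathbf p_0>0$ and $|(\lambda/\gamma)^\sharp|\le\vartheta_1<1$. At $a=0$, the left side of \eqref{stab} is therefore at least a positive constant times $|P(z)|+|P(z')|$, where
\[
P(z)=\xi\cdot(Jb)^\sharp=P_0+P_1z .
\]
Since $b^\pm$ span $\R^n$, $|P_0|+|P_1|$ has a positive lower bound. The identities $P_1(z-z')=P(z)-P(z')$ and $P_0(z-z')=zP(z')-z'P(z)$ now give the claim.
\end{proof}

\subsection{Preparation of the data}
Let $\mathbf F=F^\sharp$. Fix a smooth $\zeta_1:\R\to[-1,1]$ with $\zeta_1(r)=\sgn r$ for $|r|\ge1$. Put $\zeta_\e(a)=\zeta_1(a/\e)$ and $\zeta_0(a)=\sgn a$. To obtain \eqref{prep}, we correct $(q,Y)$ by solving \eqref{ode} to high order.

\begin{lemma}\label{data}
There are $M,\kappa>0$ such that, for all small $\e$, there exist smooth data and sources which satisfy the assumptions of Theorem \ref{thm2}. Their profile has derivative at most $C(1+\e^{-1}\mathbf 1_{|a|\le\e})$ in modulus. On $\{|a|\ge\e\}$ the source equals $F$, and the initial values of $(U,Y)$ differ from those of the sheet by $O(\e)$ in every $C^r$ norm. Near $a=0$ the source is $F^\sharp|_{\zeta_\e}$.
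\end{lemma}

\begin{proof}
Let $V$ be the Taylor series in $t$ of $(q,Y)$ for the sheet. It is continuous at $a=0$ and solves \eqref{ode} with profile $\zeta_0$. Estimates of series are meant coefficientwise, for each $x$-derivative, uniformly in $\e$. Put $L=2s+1$. For $\e\ge0$ define
\[
V^\e_{(0)}=V|_{a=0},\qquad V^\e_{(j+1)}(a)=V|_{a=0}+\int_0^a\Phi\big(a',\zeta_\e(a'),V^\e_{(j)}(a')\big)\,da',\quad j<L .
\]
Each iterate equals $V|_{a=0}+O(|a|)$. So the pressure stays positive, and the iterates are defined, for $|a|\le a_0$ with $a_0$ independent of $\e$.

Let $\varrho=|a|+\e$. We write $\phi=\cO(\varrho^j)$ if $|\p_a^i\phi|\le C_i\varrho^{j-i}$ for all $i$. We have $\zeta_\e=\cO(1)$, and integration from $0$ maps $\cO(\varrho^j)$ into $\cO(\varrho^{j+1})$. By induction, $V^\e_{(j+1)}-V^\e_{(j)}=\cO(\varrho^{j+1})$ for $\e>0$. Hence
\[
\p_aV^\e_{(L)}-\Phi(a,\zeta_\e,V^\e_{(L)})=\cO(\varrho^L).
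\]
In the same way, $V-V^0_{(L)}$ is smooth on each side and vanishes to order $L+1$ at $a=0$. Since $\zeta_\e=\zeta_0$ for $|a|\ge\e$, another induction shows that $V^\e_{(j)}-V^0_{(j)}=O(\e)$, and that all its $a$-derivatives are $O(\e)$ for $|a|\ge\e$.

Let $\chi\in C_0^\infty(-1,1)$, with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. For $\e<a_0/8$ set
\[
V^\e=V+\chi(a/a_0)\big(V^\e_{(L)}-V^0_{(L)}\big)-\chi(a/\e)\big(V-V^0_{(L)}\big).
\]
On $|a|\ge\e$, $V^\e-V$ is $O(\e)$ with all its derivatives. On $|a|\le a_0/2$ we have $V^\e=V^\e_{(L)}+(1-\chi(a/\e))(V-V^0_{(L)})$. Thus $V^\e$ is smooth, and
\begin{equation}\label{res}
\p_aV^\e-\Phi(a,\zeta_\e,V^\e)=\cO(\varrho^L)\qquad\text{for }|a|\le a_0/2 .
\end{equation}
We take $(q_0,Y_0,Y_1)$ from $V^\e$.

In the families $\mathbf W_0,\mathbf J_0,\mathbf F$ we now replace $z$ by $\chi(2a/a_0)z+(1-\chi(2a/a_0))\sgn a$. This does not change their values at $z=\zeta_\e(a)$. For $|a|\ge a_0/2$ they become independent of $z$, and we extend them by the data and the source of the sheet. In that region we modify $\zeta_\e$, independently of $\e$, to make it smooth and periodic.

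The second component of $\Phi$ at $t=0$ is $\mathbf J_0$, whatever $V$ is. Hence $j_\e:=\p_aY_0-\mathbf J_0|_{\zeta_\e}$ vanishes for $|a|\le a_0/2$, and it is $O(\e)$ with all its derivatives elsewhere. We replace $\mathbf b_0$ by $\mathbf J_0\mathbf b_0/(\mathbf J_0+j_\e)$, so that $\dv(Jb)=0$ holds exactly. Take $\cA=[-a_0/8,a_0/8]$. By Lemmas \ref{inner} and \ref{onedim}(c), the data are admissible uniformly in $\e$, if $a_0$ is small and $\kappa\le a_0/8$ is small. The first bound in \eqref{prep} is clear.

It remains to bound the time derivatives at $t=0$. For $|a|\ge a_0/4$ the data are bounded in every $C^r$, and there is nothing to prove. Let $|a|\le a_0/2$. Using
\[
\theta=\dv v+\frac{N\cdot\p_au}{\p_aY},\qquad g=\frac{\p_aq}{\p_aY},\qquad\p_tY=u\cdot N,
\]
the equations express $\p_t(U,Y)$ as an affine function of $(\nabla U,\p_aU)$, with coefficients smooth in $(U,\nabla Y,\p_aY,F)$. Let $(\hat U,\hat Y)$ be the formal series obtained from $V^\e$ through \eqref{UW}--\eqref{surf} with $z=\zeta_\e(a)$. It has the prescribed initial values, and by \eqref{res} it satisfies this evolution system up to $\cO(\varrho^L)$. Moreover $\hat U,\p_a\hat Y=\cO(1)$ and $\p_a\hat U=\cO(\varrho^{-1})$.

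We claim that the $j$-th Taylor coefficients of the exact solution and of $(\hat U,\hat Y)$ differ by $\cO(\varrho^{L-2j})$ for $j\le s$. This follows by induction on $j$: each step loses at most one power of $\varrho$ through $\p_a$, and one through the factor $\p_aU$. As $L-2s=1$, the coefficients of $U$, $Y$ and $J=\p_aY$ up to order $s$ are bounded with their $x$-derivatives. This proves \eqref{prep}.
\end{proof}

\section{Proof of the Main Results}\label{s9}

\begin{proof}[Proof of Theorem \ref{thm1}{\rm(a)}]
We keep the source of Section \ref{s8}, since it is needed for part (b). If $F=0$, the sources of Lemma \ref{data} vanish as well. Theorem \ref{thm2} gives smooth solutions $(U^\e,Y^\e)$ on a fixed interval $[0,T]$, with the pointwise bounds in \eqref{L1} and \eqref{L2}. By Section \ref{s7}, they are basic states with uniform constants.

We apply Theorem \ref{energy} in Case B, with the sheet as the second solution. The functions whose norms make up $E(0)$ are bounded for $|a|\le\e$. By Lemma \ref{data} and the equations, they are $O(\e)$ for $|a|\ge\e$. Thus $E(t)\le CE(0)\le C\e$, which proves \eqref{L2}.

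The energy controls $Y^\e-Y$ and its $a$-derivative in $L^2$. Hence $\delta_\e(t,x)=\sup_a|Y^\e-Y|$ has $L^2_x$ norm at most $C\e^{1/2}$. Define $a^*$ by $Y(t,x,a^*)=Y^\e(t,x,a)$, so that $|a^*-a|\le C\delta_\e$. In flux coordinates $U$ is Lipschitz in $a$, apart from one jump. Therefore $\int|U(a^*)-U(a)|\,da\le C\delta_\e$. The $L^1$ distance in the physical variables is
\[
\int|U^\e(a)-U(a^*)|\,J^\e\,da\,dx\le C\e^{1/2},
\]
which is \eqref{L1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}{\rm(b)}]
We embed a piece of the sheet in a periodic sheet with a source. Choose the axes so that the point is the origin and $\nabla\varphi(0)=0$. The vectors $H^\pm(0)$ are horizontal and nonzero; for $d=3$ this follows from \eqref{sheet}. Extend $U^\pm$ smoothly across the sheet. At $t=0$, let $a^\pm$ be constant on the field lines of $H^\pm$ and equal to $y-\varphi$ on the hyperplane $H^\pm(0)^\perp$. For $t>0$, transport $a^\pm$ with $u^\pm$. The sheet is invariant under both flows, so $a^\pm=0$ on it. We obtain a solution of \eqref{flux}--\eqref{kin} near the origin, with $J^\pm(0)=1$.

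The equations are invariant under dilations of $(t,x,y,a)$. After a dilation, the solution is defined for $t\le1$ and $|x_i|,|a|\le\pi$. On each side, $(q,Y,v,S,h)$ is as close as we wish in $C^2$ to
\[
\big(q(0),\ a+t\p_t\varphi(0),\ v^\pm(0),\ S^\pm(0),\ h^\pm(0)\big).
\]
Denote this state by a bar. Make $(\bar v,\bar S,\bar h)$ periodic in $a$ by smooth convex interpolation in $|a|\ge2$. Let $\chi_0(x,a)$ be a cut-off supported in $(-2,2)^d$ and equal to $1$ near the origin. Replace each of $q,Y,v$ and $S|_{t=0}$ by $\bar\phi+\chi_0(\phi-\bar\phi)$.

We treat $h|_{t=0}$ differently, to keep it divergence free. If $n=2$, write $h-\bar h=\nabla^\perp\Theta$ with $\Theta|_{x=0}=0$, and take $\bar h+\nabla^\perp(\chi_0\Theta)$. If $n=1$, then $h$ does not depend on $x$, and we take $\bar h+\chi_0(0,a)(h-\bar h)$. For $t>0$, define $S$ and $h$ by $DS=0$ and \eqref{h}. Put $J=\p_aY$ and $b=h/J$. Define $u_d,H_d,g,\theta$ by \eqref{kin}, put $p=q-\frac12|H|^2$, and define $F$ by the first two equations in \eqref{flux}.

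For a short time this is a smooth periodic sheet with nested surfaces and source $F$. It satisfies \eqref{sheet} at $t=0$, because its traces are close to constants which do. Near the origin it coincides with the given sheet, by uniqueness for the transport equations. So $F$ and $F^\sharp$ vanish near the origin.

The proof of (a) gives smooth solutions with source $F^\sharp|_{\zeta_\e}$ near $a=0$, which satisfy \eqref{L1}. The maps $Y^\e$ are uniformly bi-Lipschitz in $a$, uniformly Lipschitz in $(t,x)$, and vanish at the origin. Hence the source vanishes in a physical neighbourhood of the origin which does not depend on $\e$. There $U^\e$ solves \eqref{MHD}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $V$ be the series in \eqref{ode}, and let $\zeta_j,\bar V_j$ be mollifications of $\zeta,V$ in $a$. Then $\zeta_j\to\zeta$ almost everywhere, and $|\zeta_j'|\le M$ outside $\cA_{\kappa/2}$ for large $j$. The series $\bar V_j$ converge to $V$ uniformly and are uniformly Lipschitz in $a$. As before, such statements refer to each coefficient and each $x$-derivative. Put
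\[
V_j(a)=V(0)+\int_0^a\big(\Phi(a',\zeta_j,\bar V_j)-c_j\big)\,da' ,
\]
where the series $c_j(t,x)$ is chosen to make $(q_j,Y_j-a)$ periodic. By \eqref{ode} and dominated convergence, $c_j\to0$ and $V_j\to V$ uniformly. The $V_j$ are smooth and uniformly Lipschitz in $a$.

Solve \eqref{surf}--\eqref{Jg} formally with $\bar V_j$, for all $(a,z)$. Keep the resulting families $\mathbf v$, $\mathbf S$ and $\mathbf h=\mathbf J\mathbf b$. Subtract $c_j$ from $(\mathbf J\mathbf g,\mathbf J)$, and replace $\bar V_j$ by $V_j$. In view of \eqref{h}, all of \eqref{kin} and the last line of \eqref{flux} hold formally for $z=\zeta_j(a)$. The first two equations in \eqref{flux} define a formal family of sources $\mathbf F_j$.

The coefficients of $\mathbf F_j$ are smooth functions of $(x,a,z)$ and of finitely many $x$-derivatives of coefficients of $\bar V_j,V_j,c_j$. They vanish when $V_j=\bar V_j$ and $c_j=0$. So they are bounded in every norm $\fn{\cdot}_r$, and they tend to zero with their $(x,z)$-derivatives.

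Truncate $\mathbf F_j$ at degree $s=s_0$, and take the initial values of the formal solution as data. The exact solution has the same Taylor coefficients up to order $s$, so \eqref{prep} holds uniformly in $j$. By Lemma \ref{onedim}(c), the data are admissible for large $j$, with $\kappa/2$ and $\cA_{\kappa/2}$ in place of $\kappa$ and $\cA$. Section \ref{s7} gives basic states with uniform constants on a fixed interval $[0,T]$.

Along a subsequence, the families $\mathbf U_j,\mathbf g_j$ and the functions $q_j,Y_j$ converge uniformly with their first tangential derivatives. Hence $U_j,ZU_j$ and $g_j$ converge boundedly and almost everywhere. We may also assume that $J_j$ and $ZJ_j$ converge weakly-$*$. The equations are linear in $J$, so we can pass to the limit. We obtain a layered solution with $F=0$ and the given data, and it is a basic state.

Finally, for any layered solution, $(U,Y)|_{t=0}$ determines the initial values of $J$, $g$, $\p_tY$, $\p_tJ=\p_a\p_tY$ and $\theta$, and hence of $\p_tU$. If a second layered solution has the same data, then $E(0)=0$ in Case B. By Theorem \ref{energy}, the two solutions coincide.
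\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, \emph{Comm. Partial Differential Equations} 14 (1989).

\bibitem{BP} D. Benedetto, M. Pulvirenti, From vortex layers to vortex sheets, \emph{SIAM J. Appl. Math.} 52 (1992).

\bibitem{CLS} R. E. Caflisch, M. C. Lombardo, M. Sammartino, Vortex layers of small thickness, \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem{CW} G.-Q. Chen, Y.-G. Wang, Existence and stability of compressible current-vortex sheets in three-dimensional magnetohydrodynamics, \emph{Arch. Ration. Mech. Anal.} 187 (2008).

\bibitem{CGM} C. Cheverry, O. Gu\`es, G. M\'etivier, Large-amplitude high-frequency waves for quasilinear hyperbolic systems, \emph{Adv. Differential Equations} 9 (2004).

\bibitem{CG} A. Corli, O. Gu\`es, Stratified solutions for systems of conservation laws, \emph{Trans. Amer. Math. Soc.} 353 (2001).

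\bibitem{EFM2} A. Enciso, A. J. Fern\'andez, D. Meyer, Desingularization of vortex sheets for the 2D Euler equations, arXiv:2505.18655.

\bibitem{EFM3} A. Enciso, A. J. Fern\'andez, D. Meyer, Vortex-sheet desingularization for three-dimensional ideal fluids, arXiv:2607.19233.

\bibitem{Ka} T. Kato, The Cauchy problem for quasi-linear symmetric hyperbolic systems, \emph{Arch. Ration. Mech. Anal.} 58 (1975).

\bibitem{Ma} A. Majda, \emph{Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}, Springer, 1984.

\bibitem{MSTY} A. Morando, P. Secchi, P. Trebeschi, D. Yuan, Nonlinear stability and existence of two-dimensional compressible current-vortex sheets, \emph{Arch. Ration. Mech. Anal.} 247 (2023); arXiv:2305.02784.

\bibitem{See} R. T. Seeley, Extension of $C^\infty$ functions defined in a half space, \emph{Proc. Amer. Math. Soc.} 15 (1964).

\bibitem{Se} D. Serre, Oscillations non lin\'eaires des syst\`emes hyperboliques: m\'ethodes et r\'esultats qualitatifs, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 8 (1991).

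\bibitem{SWZ} Y. Sun, W. Wang, Z. Zhang, Nonlinear stability of the current-vortex sheet to the incompressible MHD equations, \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem{Su} B. R. Suydam, Stability of a linear pinch, in \emph{Proc. Second U.N. Conference on the Peaceful Uses of Atomic Energy}, vol. 31, Geneva, 1958.

\bibitem{Ta} M. E. Taylor, \emph{Pseudodifferential Operators and Nonlinear PDE}, Birkh\"auser, 1991.

\bibitem{T05} Y. Trakhinin, Existence of compressible current-vortex sheets: variable coefficients linear analysis, \emph{Arch. Ration. Mech. Anal.} 177 (2005).

\bibitem{T09} Y. Trakhinin, The existence of current-vortex sheets in ideal compressible magnetohydrodynamics, \emph{Arch. Ration. Mech. Anal.} 191 (2009).

\bibitem{Z} J. Zhang, On the incompressible limit of current-vortex sheets with or without surface tension, arXiv:2405.00421.

\end{thebibliography}

\end{document}
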